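\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\chib}{\underline{\chi}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\title{\textbf{On the formation of black holes for the Einstein--Dirac system}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the collapse of a Dirac field of any mass $m\ge0$ can form a
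black hole. We construct smooth, complete, asymptotically flat Cauchy data on
$\R^3$ whose maximal development has a complete future null infinity and an
event horizon lying strictly to the future of the data. At late advanced times
the solution is exactly Schwarzschild, up to and including a part of the
spacelike singularity. The mass is supplied by the spinor: the metrics
approximate in $C^1$ any prescribed Vaidya collapse whose horizon starts at a
regular centre. The mass function need not be monotone, so the system also
admits trapped surfaces visible from infinity, and event horizons which lose
almost all of their area. No symmetry reduction is used. The main observation
is that in a double null gauge the energy flux of the spinor enters only a
constraint equation, which makes a large collapse a small perturbation for the
evolution equations.
\end{abstract}

\section{Introduction}

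Whether black holes form from regular initial data is a basic question for any
matter model in general relativity. In vacuum, Christodoulou \cite{Chr} proved
the formation of trapped surfaces from characteristic data, and Li and Yu
\cite{LY} obtained it from asymptotically flat Cauchy data. Spacetimes with an
event horizon and a complete null infinity were then constructed by Li and Mei
\cite{LM}, and with a prescribed final state by Kehle and Unger \cite{KU}; see
also \cite{Cz}. For a massive scalar field, Cauchy data which form a trapped
surface were recently constructed in \cite{Yu}.

This paper concerns the Einstein--Dirac system, which couples gravity to a
spin-$1/2$ field. Minkowski space is known to be stable for this system
\cite{Chen,LMZ}, and so is the Schwarzschild exterior in the spherically
symmetric massless model \cite{Tre}. Zhao and Wu \cite{ZW1} proved semi-global
existence for the characteristic initial value problem (CIVP) without symmetry,
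and named black hole formation by spinor collapse as the aim of their
programme. In \cite{ZW2} they proved the formation of a trapped surface from
characteristic data for a massless Weyl spinor. To our knowledge, the formation
of an event horizon by the collapse of a spinor field has remained open, with
or without mass.

There is a specific difficulty in passing from trapped surfaces to black holes
here. The Dirac energy-momentum tensor violates the null energy condition.
Neither Penrose's theorem \cite{Pen} nor the theorem which places trapped
surfaces inside the black hole \cite[\S9.2]{HE} applies, and we shall see that
the conclusion of the latter is false. The horizon and the singularity must
therefore be constructed directly.

We do this for every $m\ge0$. Consider a Vaidya spacetime \cite{Vai}, in which
ingoing null dust changes the mass from $0$ to $M_+>0$, and suppose that its
event horizon starts at a regular point of the centre. Theorem~\ref{main}
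gives smooth Einstein--Dirac solutions which converge to it in $C^1$, from an
arbitrarily early Cauchy slice to a null cone inside the black hole. After the
pulse has passed they are exactly Schwarzschild. The energy of their
gravitational radiation tends to zero, so it is the Dirac field that
collapses. If the Vaidya mass overshoots $M_+$, the same solutions violate the
area theorem and contain visible trapped surfaces (Corollary~\ref{cor}).

The spinor we use has amplitude $\eps^{1/2}$ and frequency $\eps^{-1}$ in
advanced time, so its flux $T_{44}$ has size one. The point is that the
evolution equations can be written without ever differentiating the spinor in
the fast direction. For this we subtract a spinor bilinear from the torsion of
the null foliation. The resulting system is solved exactly by the Vaidya metric
with $\psi=0$, and our data are $\eps^{1/2}$-close to that solution. The flux
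appears only in the Raychaudhuri equation on one cone, where it can be
prescribed. We solve the system backwards from inside the black hole, in a
class of functions analytic in the angles, and then attach a regular centre.

Several ingredients come from earlier work. Null dust as a high-frequency limit
is a well-known mechanism; see \cite{LR,HL}. Gluing inside the black hole and
solving towards the past is the scheme of \cite{LM}, and prescribing the final
exterior follows \cite{KU}. Analytic solutions in double null gauge were
studied in \cite{CN}, and our majorant argument is a version of that of
Wagschal \cite{Wag}. The centre is attached by gluing in the sense of
\cite{CS}, using Bogovskii operators as in \cite{MOT}. Removing the
obstructions to gluing with localised sources is an idea from \cite{CR,MOT}.

\paragraph{Conventions.}
The signature is $(-,+,+,+)$. Letters $a,b,c,d$ are frame indices, and
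$A,B\in\{1,2\}$ are frame indices on spheres. The connection coefficients are
$\omega_{abc}=g(\nabla_{e_a}e_b,e_c)$. The Minkowski and Euclidean metrics are
$g_0$ and $h_E$. Constants may depend on $m$, on the Vaidya background and on
the initial time, but never on $\eps$.

\subsection{Outline of the article}
Section~\ref{s2} introduces the Einstein--Dirac system. Section~\ref{s3}
describes the background, derives the reduced equations and formulates the
CIVP. Section~\ref{s4} contains the norms, the main theorem and the strategy.
The proof is in Section~\ref{s5}. Appendix~\ref{app} gives the reduction to
wave equations used near the centre.

\section{Einstein--Dirac system}\label{s2}

Let $\gamma_a=\gamma(e_a)$ denote Clifford multiplication, with
$\gamma_a\gamma_b+\gamma_b\gamma_a=-2g_{ab}$. In an orthonormal frame,
$\gamma_0$ is Hermitian and the spatial matrices are anti-Hermitian. For a
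spinor $\psi$ with values in $\mathbb C^4$ put
\[
\bar\psi=\psi^\dagger\gamma_0,\qquad
\nabla_a\psi=e_a\psi+\tfrac14\omega_{abc}\gamma^b\gamma^c\psi,\qquad
D=\gamma^a\nabla_a .
\]
The Einstein--Dirac system is
\begin{equation}\label{ED}
iD\psi=m\psi,\qquad G_{ab}=T_{ab}[\psi]:=
\tfrac12\re\big(i\bar\psi\gamma_a\nabla_b\psi+i\bar\psi\gamma_b\nabla_a\psi\big),
\end{equation}
where $G$ is the Einstein tensor. Splitting $\psi$ into two Weyl spinors gives
the form used in \cite{ZW1}, up to normalisation. Left-handed solutions with
$m=0$ are the solutions of the Einstein--Weyl system of \cite{ZW2}.

For an arbitrary pair $(g,\psi)$ let $\Delta=(iD-m)\psi$ and
$\widetilde T=T-\frac12 g\re(\bar\psi\Delta)$. Then
\begin{align}
(iD+m)\Delta&=(\nabla^a\nabla_a-\tfrac14\Scal-m^2)\psi,\label{lich}\\
\nabla^a\widetilde T_{ab}&=-\re(\bar\Delta\nabla_b\psi)
 +\tfrac12\re(i\bar\psi\gamma_b\nabla^a\nabla_a\psi).\label{divT}
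\end{align}
The first identity is the Lichnerowicz formula. For the second, recall that
$\bar\psi\gamma_b\psi$ is real for every spinor, and that
$\gamma^a[\nabla_a,\nabla_b]$ is a real multiple of $\Ric_{bc}\gamma^c$. Hence
\[
\nabla^a\re(i\bar\psi\gamma_a\nabla_b\psi)
=\re(\bar\psi\nabla_b\Delta-\bar\Delta\nabla_b\psi),\qquad
\nabla^a\re(i\bar\psi\gamma_b\nabla_a\psi)
=\re(i\bar\psi\gamma_b\nabla^a\nabla_a\psi),
\]
and \eqref{divT} follows. In particular, the Dirac equation on any metric
implies $\dv T=0$ and $\tr T=m\bar\psi\psi$.

Cauchy data on a three-manifold are triples $(h,k,\psi)$ which satisfy
\begin{equation}\label{constr}
\mathcal G(h,k):=\Big(\tfrac12\big(\Scal_h+(\tr k)^2-|k|^2\big),\ \dv k-d\tr k\Big)
=\tau[\psi;h,k].
\end{equation}
Here $\tau=(T_{00},T_{0j})$, with the normal derivative of $\psi$ eliminated by
the Dirac equation. It is a real quadratic form in $(\psi,\p\psi)$, invariant
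under constant phase rotations, whose coefficients are smooth functions of
$(h,\p h,k)$. Smooth data have a maximal globally hyperbolic development, which
contains every other globally hyperbolic development \cite{MN}.

\section{Basic geometric setting, reduced equations and the formulation of the CIVP}
\label{s3}

\subsection{Basic geometric setting}

Let $M(v)\ge0$ be smooth, with $M'$ compactly supported in $(0,v_1)$,
$M(0)=0$ and $M_+:=M(v_1)>0$. On $\R^{1+3}\setminus\{r=0,\,t\ge0\}$, with
$r=|x|$ and $v=t+r$, the Vaidya metric is
\[
\bar g=g_0+\frac{2M(v)}r\,dv^2,\qquad \Ric(\bar g)=\frac{2M'(v)}{r^2}\,dv^2 .
\]
It is flat for $v\le0$ and Schwarzschild of mass $M_+$ for $v\ge v_1$. The
covector $dt$ is timelike everywhere. Outgoing radial null rays solve
\begin{equation}\label{ray}
2\p_vr=1-2M(v)/r .
\end{equation}
The event horizon is the solution $r_H$ with $r_H(v_1)=2M_+$. We call $M$
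\emph{admissible} if $r_H$ exists and is positive on $[0,v_1]$. This holds
whenever $v_1<4M_+$, because $2r_H'\le1$.

Assume that $M$ is admissible. For $u<0$ let $r(u,\cdot)$ be the solution of
\eqref{ray} which equals $(v-u)/2$ for $v\le0$. Then $\p_ur<0$ and
\[
\bar g=-4\bar\Omega^2du\,dv+r^2\mathring\sigma,\qquad \bar\Omega^2=-\tfrac12\p_ur,
\]
where $\mathring\sigma$ is the unit round metric. The horizon is
$u=u_H:=-2r_H(0)$. By continuity and comparison we can fix
$u_\star\in(u_H,0)$ such that $r>0$ on $(-\infty,u_\star]\times[0,v_1]$. Fix
also $0<\delta<\min(|u_\star|,u_\star-u_H)$. For $u_0<u_\star$, to be chosen
later, set
\[
\mathcal D=[u_0,u_\star]\times[-\delta,v_1]\times S^2,\qquad
\mathcal N_\star=\mathcal D\cap\{u=u_\star\}.
\]
The spheres of constant $(u,v)$ are denoted by $\mathcal S_{u,v}$. The outgoing
cone $\mathcal N_\star$ lies inside the black hole of $\bar g$.

On $\mathcal D$ we look for metrics of the form
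\begin{equation}\label{gauge}
g=-4\Omega^2du\,dv+\sigma(d\theta-b\,du,\,d\theta-b\,du),
\end{equation}
where $\sigma$ is a metric and $b$ a vector field on $\mathcal S_{u,v}$. If
$\mathring e_A$ is an oriented orthonormal frame of $\mathring\sigma$, regard
$\sigma$ as a matrix in this frame and put
\[
e_A=(\sigma^{-1/2})_{AB}\mathring e_B,\qquad e_3=\Omega^{-1}(\p_u+b),\qquad
e_4=\Omega^{-1}\p_v .
\]
Then $g(e_3,e_4)=-2$. Spinor components refer to this frame, with
$e_0=\frac12(e_3+e_4)$. The following relations are standard \cite{Chr}:
\begin{equation}\label{conn}
\begin{gathered}
\omega_{A4B}=\chi_{AB}=\frac{(\p_v\sigma)(e_A,e_B)}{2\Omega},\qquad
\omega_{A3B}=\chib_{AB}=\frac{(\p_u\sigma+\mathcal L_b\sigma)(e_A,e_B)}{2\Omega},\\
\omega_{33A}=\omega_{44A}=0,\qquad
\omega_{334}=-2e_3\log\Omega,\qquad\omega_{443}=-2e_4\log\Omega,\\
\omega_{A43}=2\zeta_A,\qquad \p_vb=-4\Omega^2\zeta_Ae_A .
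\end{gathered}
\end{equation}

The spin frame bundle of the round sphere is $SU(2)\to S^2$. We regard tensors
and spinors on $S^2$ as $U(1)$-equivariant functions on $SU(2)$. The round
covariant derivative is then $X=(X_1,X_2)$, where $X_1,X_2$ are the horizontal
left-invariant vector fields.

\subsection{Reduced equations}

The matrices $P_+=\frac14\gamma_3\gamma_4$ and $P_-=\frac14\gamma_4\gamma_3$
are complementary Hermitian projections. They satisfy
$\gamma_0\gamma_4=2P_+$ and $\gamma_0\gamma_3=2P_-$, and $\gamma_0\gamma_A$
exchanges their ranges. Put $\psi_\pm=P_\pm\psi$. We introduce the
\emph{renormalised torsion}
\[
z_A=\zeta_A-s_A,\qquad s_A=\tfrac12\re(i\bar\psi_+\gamma_A\psi_-),
\]
and the unknowns
\[
q=(\sigma,\log\Omega),\quad p_3=\p_uq,\quad p_4=\p_vq,\quad q'=Xq,\quad b'=Xb,
\]
\[
U=(U^1,U^2),\qquad U^1=(q,q',p_4,z,\psi_+),\qquad U^2=(p_3,b,b',\psi_-).
\]
Complex components are treated as pairs of real ones. An \emph{angular
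expression} is one of the form $\mathsf A_A(U)X_AU+\mathsf B(U)$, where
$\mathsf A_A$ and $\mathsf B$ are real analytic on $\{\sigma>0\}$ and have no
other dependence on the point. Finally, let $E=\Ric-T+\frac12g\tr T$.

\begin{lemma}[structure of the equations]\label{structure}
There are angular expressions $D_\pm,F,Z_3,Z_4$ with the following properties.
The Dirac equation on \eqref{gauge} is equivalent to
$\p_u\psi_+=D_+$, $\p_v\psi_-=D_-$. When it holds,
\[
E_{AB}=E_{34}=0\iff\p_u\p_vq=F,\qquad
E_{3A}=0\iff\p_uz=Z_3,\qquad E_{4A}=0\iff\p_vz=Z_4 .
\]
\end{lemma}

\begin{proof}
Write $\equiv$ for equality modulo angular expressions. We compute at a point
of $S^2$, using a frame $\mathring e_A$ which is parallel along geodesics from
that point. The round connection form vanishes there, and its first derivatives
are universal constants. By the Koszul formula and \eqref{conn}, every
$\omega_{abc}$ is an analytic function of $U$, apart from terms linear in that
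connection form. In particular $\p_ub$ does not occur. Hence
$e_A(\omega_{bcd})\equiv0$ and all products $\omega\omega\equiv0$.

We have $D=-\frac12\gamma_3\nabla_4-\frac12\gamma_4\nabla_3+\gamma_A\nabla_A$
and $\ker\gamma_3\cap\ker\gamma_4=0$. Multiplying by $\gamma_3$ and by
$\gamma_4$ shows that the Dirac equation is equivalent to
\[
2P_+\nabla_3\psi=\gamma_3(\gamma_A\nabla_A+im)\psi,\qquad
2P_-\nabla_4\psi=\gamma_4(\gamma_A\nabla_A+im)\psi .
\]
This proves the first claim. From now on $e_3\psi_+\equiv0\equiv e_4\psi_-$.

The frame formula for the Ricci tensor is
\[
\Ric_{bc}=e_A(\omega_{bcA})-\tfrac12e_3(\omega_{bc4})-\tfrac12e_4(\omega_{bc3})
-e_b(\dv e_c)+\omega\omega ,
\]
and $\dv e_4=\tr\chi+e_4\log\Omega$. The quantities $\p_uq'=Xp_3$,
$\p_vq'=Xp_4$, $\p_vb$ and $\p_vb'$ are angular expressions. Therefore
\begin{align*}
\Ric_{AB}&\equiv\tfrac12e_3\chi_{AB}+\tfrac12e_4\chib_{AB}
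 \equiv\tfrac12\Omega^{-2}(\p_u\p_v\sigma)(e_A,e_B),\\
\Ric_{34}&\equiv-(e_4e_3+e_3e_4)\log\Omega-e_3\tr\chi
 \equiv-\Omega^{-2}\big(2\p_u\p_v\log\Omega+\tfrac12\tr_\sigma\p_u\p_v\sigma\big),\\
\Ric_{A3}&\equiv e_3\zeta_A,\qquad \Ric_{A4}\equiv-e_4\zeta_A .
\end{align*}
On the matter side, $T_{AB}\equiv0$ and $\tr T\equiv0$. Also
$T_{34}\equiv\re(i\psi_-^\dagger e_4\psi_-+i\psi_+^\dagger e_3\psi_+)\equiv0$.
Since $\gamma_0\gamma_A$ is Hermitian and exchanges the ranges of $P_\pm$,
\[
T_{3A}\equiv\tfrac12\re(i\bar\psi_+\gamma_Ae_3\psi_-)\equiv e_3s_A,\qquad
T_{4A}\equiv\tfrac12\re(i\bar\psi_-\gamma_Ae_4\psi_+)\equiv-e_4s_A .
\]
Thus $E_{3A}\equiv\Omega^{-1}\p_uz_A$ and $E_{4A}\equiv-\Omega^{-1}\p_vz_A$.
The equations $E_{AB}=E_{34}=0$ form a triangular linear system for
$\p_u\p_vq$, and we define $F$ by solving it.
\end{proof}

Put $\beta(U)=-4\Omega^2(z_A+s_A)e_A$. Treating the components of $U$ as
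independent, we obtain the \emph{reduced system}
\begin{equation}\label{red}
\begin{gathered}
\p_uq=p_3,\qquad\p_uq'=Xp_3,\qquad\p_up_4=F,\qquad\p_uz=Z_3,\qquad\p_u\psi_+=D_+,\\
\p_vp_3=F,\qquad\p_vb=\beta(U),\qquad\p_vb'=X\beta(U),\qquad\p_v\psi_-=D_- .
\end{gathered}
\end{equation}
All right-hand sides are angular expressions. They are $U(1)$-equivariant when
$U$ comes from a pair $(g,\psi)$. Averaging over $U(1)$, we may assume that
they and $Z_4$ are equivariant for all $U$.

The only nonzero component of $\Ric(\bar g)$ is $\Ric_{44}$. So the pair
$(\bar g,0)$ gives a solution $\bar U(u,v)$ of \eqref{red}, which also
satisfies $\p_vz=Z_4$. This solution is constant on $SU(2)$.

\subsection{The formulation of the characteristic initial value problem}

\begin{lemma}[data and propagation of the constraints]\label{civp}
Let $U$ be a smooth equivariant solution of \eqref{red} on $\mathcal D$ which
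equals $\bar U$ near $v=v_1$. Suppose that on $\mathcal N_\star$ we have
$\sigma=\phi^2\mathring\sigma$, $q'=Xq$, $p_4=\p_vq$, $\p_vz=Z_4$ and
\begin{equation}\label{raych}
\p_v(\Omega^{-2}\p_v\phi)=-\Omega^{-1}\phi\,\re(i\psi_+^\dagger\p_v\psi_+).
\end{equation}
Then $(g,\psi)$ solves \eqref{ED} on $\mathcal D$.
\end{lemma}

\begin{proof}
By \eqref{red}, the differences $q'-Xq$ and $p_4-\p_vq$ are independent of $u$,
and $b'-Xb$ is independent of $v$. So all three vanish, and $U$ is the set of
variables attached to $(g,\psi)$. By Lemma~\ref{structure}, the Dirac equation
holds, $E_{AB}=E_{34}=E_{3A}=0$ on $\mathcal D$, and $E_{4A}=0$ on
$\mathcal N_\star$.

On $\mathcal N_\star$ the Raychaudhuri equation reads
$\Ric_{44}=-2\phi^{-1}\p_v(\Omega^{-2}\p_v\phi)$. There
$e_A=\phi^{-1}\mathring e_A$, so $\omega_{4AB}=0$. The connection terms in
$T_{44}$ then vanish, because $\omega_{44A}=0$, $\gamma_4\gamma^3=0$,
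$\gamma_4\gamma^4\gamma^3=\gamma_4$ and $\bar\psi\gamma_4\psi$ is real. Hence
$T_{44}=2\Omega^{-1}\re(i\psi_+^\dagger\p_v\psi_+)$, and \eqref{raych} says
that $E_{44}=0$ on $\mathcal N_\star$.

Since $\tr E=0$, we have $E=G-T$, so $\dv E=0$. Contract this identity with
$e_A$. The components $E_{33}$ and $E_{44}$ enter only through
$\omega_{44A}=\omega_{33A}=0$. We get a linear homogeneous ODE for
$(E_{41},E_{42})$ along $e_3$, so $E_{4A}=0$ on $\mathcal D$. Contraction with
$e_4$ now gives a linear homogeneous ODE for $E_{44}$ along $e_3$, so
$E_{44}=0$. Contraction with $e_3$ gives one for $E_{33}$ along $e_4$, and
$E_{33}=0$ at $v=v_1$. Thus $E=0$.
\end{proof}

\section{Main theorem and the strategy of proof}\label{s4}

\subsection{Norms}

The $C^k$ norms of metrics refer to the coordinates $(t,x)$. Outside the gauge
\eqref{gauge}, spinors are measured in the frame obtained from
$\p_1,\p_2,\p_3,\p_t$ by the Gram--Schmidt process.

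For a smooth function $f$ on $SU(2)$ define a formal power series in $\rho$ and
a norm by
\[
[f]=\sum_{k\ge0}\frac{\rho^k}{k!}\max_{|I|=k}\|X_If\|_{L^\infty},\qquad
\|f\|_R=[f]\big|_{\rho=R}.
\]
Here $X_I$ runs over words in $X_1,X_2$, and for vector-valued $f$ we also take
the maximum over components. These words control all derivatives, since
$X_1,X_2,[X_1,X_2]$ span the tangent space. Write $\ll$ for coefficientwise
inequality of power series. The Leibniz rule gives
\begin{equation}\label{leib}
[f_1f_2]\ll[f_1][f_2],\qquad [X_Af]\ll\p_\rho[f].
\end{equation}
So $\|\cdot\|_R$ is a Banach algebra norm. The matrix entries of $SU(2)$
satisfy $|X_If|\le C^{|I|}$, and hence have finite norm for every $R$.

\subsection{Main theorem and strategy of proof}

Suppose that a future development contains the Schwarzschild region
\[
\mathcal E=\{v\ge v_1,\ r>2M_+,\ t\ge-t_0\}.
\]
Then it has the complete future null infinity of Schwarzschild. Its black hole
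region $\mathcal B$ is the complement of $J^-(\mathcal E)$, and its event
horizon is $\p\mathcal B$.

\begin{theorem}[black hole formation for the Einstein--Dirac system]\label{main}
Let $m\ge0$, let $M$ be admissible, and let $t_0>\max(|u_H|,2\max M)$. There is
$u_1\in(u_H,0)$ such that the following holds for all small $\eps>0$. There are
smooth, complete, asymptotically flat data for \eqref{ED} on
$\Sigma=\{t=-t_0\}\cong\R^3$ whose maximal future development
$(g_\eps,\psi_\eps)$ contains
\[
V=\{u<u_1,\ t\ge-t_0\}
\]
and has these properties.
\begin{enumerate}
\item[(i)] On $V\cap\{v\ge v_1\}$ we have $\psi_\eps=0$, and $g_\eps=\bar g$ is
the Schwarzschild metric of mass $M_+$. In particular, future null infinity is
complete.
\item[(ii)] $\|g_\eps-\bar g\|_{C^1(V)}+\|\psi_\eps\|_{C^0(V)}\le C\eps^{1/4}$,
and $T[\psi_\eps]\to2M'(v)r^{-2}dv^2$ in distributions as $\eps\to0$.
\item[(iii)] $\Sigma$ contains no closed trapped surface and does not meet
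$\mathcal B$.
\item[(iv)] In $V\cap\{v\ge0\}$ the black hole region is exactly
$\{u\ge u_H\}$. It contains trapped spheres. For $u_H<u<u_1$ the outgoing cones
of constant $u$ have future incomplete generators, along which the Kretschmann
scalar is unbounded.
\end{enumerate}
If $m=0$, the field $\psi_\eps$ can be taken left-handed, and the theorem holds
for the Einstein--Weyl system.
\end{theorem}

\begin{corollary}[failure of the classical black hole theorems]\label{cor}
If $\max M>M_+$ and $\eps$ is small, the spacetime of Theorem~\ref{main}
contains trapped spheres in $J^-(\mathcal E)$, and the area of its event horizon
strictly decreases on some interval of $v$. For suitable $M$, the final area is
an arbitrarily small fraction of the area of an earlier section.
\end{corollary}

\begin{remark}
Along $\Sigma$ we have $\bar g-g_0=O(1/t_0)$ in $C^1$. So the initial metric
can be made arbitrarily close to flat in $C^1$, with $M_+$ fixed. In
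$V\cap\{v\ge0\}$ the shears of both null foliations are $O(\eps^{1/2})$ by
Proposition~\ref{pulse}. Gravitational radiation therefore contributes only
$O(\eps)$ to the energy flux.
\end{remark}

\begin{remark}
The theorem constructs solutions. It does not assert that the formation of the
event horizon is stable, and it does not describe the past of $\Sigma$ or the
black hole interior beyond $V$.
\end{remark}

\noindent\textbf{Strategy of proof.}
We first show that $\bar U$ is a stable solution of \eqref{red} on all of
$\mathcal D$, provided the data are small in $\|\cdot\|_R$ for a large $R$. No
smallness is required of $v$-derivatives. We then choose an oscillating
$\psi_+$ on $\mathcal N_\star$ which reproduces the Vaidya flux in
\eqref{raych}, put exact Schwarzschild data on $v=v_1$, and solve to the past.

In the strip $-\delta\le v\le0$ the solution is close to Minkowski space with
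all derivatives. We fill it in with a ball which lies inside the black hole.
The ten obstructions to this gluing are removed by small Dirac fields, whose
energy can have either sign. The correction propagates backwards only into
$\{v<0\}$, where Cauchy stability applies.

\section{Main analysis}\label{s5}

\subsection{Estimates for the reduced system}

Let $Q=[0,L_1]\times[0,L_2]$. For $W=(W^1,W^2):Q\times SU(2)\to\R^d$ consider
\begin{equation}\label{gours}
W^1(x,y)=f(y)+\int_0^yF^0(0,y')\,dy'+\int_0^xF^1(x',y)\,dx',\qquad
W^2(x,y)=\int_0^yF^2(x,y')\,dy'.
\end{equation}
Each $F^i$ has the form $\mathsf A_A(x,y,W)X_AW+\mathsf B(x,y,W)$. The
coefficients are smooth in $(x,y)\in Q$ and extend holomorphically in $W$ to a
fixed neighbourhood of $0$, and $\mathsf B(x,y,0)=0$.

\begin{proposition}\label{goursat}
There are $R,\eta_0>0$, depending only on $Q$ and the $F^i$, with the following
property. Let $f$ be a smooth function of $y$ with values in the space normed
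by $\|\cdot\|_R$, and let $\sup_y\|f(y)\|_R\le\eta\le\eta_0$. Then
\eqref{gours} has a smooth solution such that:
\begin{enumerate}
\item[(a)] $|X_I\p_x^jW|\le C_{I,j}\eta$ for all $I,j$;
\item[(b)] if $\|\p_y^kf\|_R\le C_k\eta$ on an interval $J$ for all $k$, then
every derivative of $W$ is $O(\eta)$ for $y\in J$;
\item[(c)] if $f=0$ on $[0,y_0]$, then $W=0$ for $y\le y_0$.
\end{enumerate}
If $f$ and the $F^i$ are $U(1)$-equivariant, so is $W$.
\end{proposition}

\begin{proof}
\emph{Majorants.} Put $L=L_1+L_2$, and let $\lambda\ge1$ be chosen below. Set
$R=\lambda L+2$, $R_j=\lambda L+2^{-j}$ and
\[
\Phi_j(\rho)=c_0\sum_{k\ge0}\frac{\rho^k}{R_j^k(k+1)^2},\qquad
\Theta_j(s)=e^{\lambda s}\Phi_j(\rho+\lambda s)\quad(0\le s\le L).
\]
The absolute constant $c_0$ is chosen so that $\Phi_j^2\ll\Phi_j$. This
inequality is preserved by the shift and by $\p_\rho$. Hence
\begin{equation}\label{maj}
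\Theta_j^2\ll e^{\lambda L}\Theta_j,\qquad
\Theta_j\p_\rho\Theta_j\ll e^{\lambda L}\p_\rho\Theta_j,\qquad
\p_s\Theta_j=\lambda(\Theta_j+\p_\rho\Theta_j).
\end{equation}
Also $\Theta_j\ll\Theta_{j+1}$ and $\p_\rho\Theta_j\ll C_j\Theta_{j+1}$. Let
$\tn W_j$ be the least $K$ such that $[W(x,y)]\ll K\Theta_j(x+y)$ on $Q$. The
functions with all $X_IW$ continuous and $\tn W_j<\infty$ form a Banach space.
Since $R_j<R$, we have $\tn f_j\le C\eta$.

\emph{Existence.} Let $\tn W_j,\tn{\widetilde W}_j\le K$, where $Ke^{\lambda L}$
is smaller than a constant determined by the $F^i$. Let $\mathsf a$ be any
coefficient of the $F^i$. Expanding it in powers of $W$ and using \eqref{leib}
and \eqref{maj} gives
\[
[\mathsf a(W)]\ll C+CK\Theta_j,\qquad
[\mathsf a(W)-\mathsf a(\widetilde W)]\ll C\tn{W-\widetilde W}_j\,\Theta_j .
\]
Consequently
\begin{equation}\label{lip}
[F^i(W)-F^i(\widetilde W)]\ll C_0\tn{W-\widetilde W}_j(\Theta_j+\p_\rho\Theta_j)
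=\frac{C_0}\lambda\tn{W-\widetilde W}_j\,\p_s\Theta_j ,
\end{equation}
where $C_0$ is independent of $\lambda$ and $j$. Each of the three integrals in
\eqref{gours}, applied to $\p_s\Theta_j$, is $\ll\Theta_j(x+y)$. Choose
$\lambda\ge4C_0$, and then $\eta_0$ small. The right side of \eqref{gours} is
now a contraction, with constant $\frac12$, on a ball of radius $C\eta$ for
$\tn\cdot_0$. The Picard iterates $W_n$, starting from $W_0=0$, are smooth and
converge to a solution. Property (c) and equivariance hold for each iterate.

\emph{Derivatives.} We bound $\tn{\p^\alpha W_n}_j$ uniformly in $n$, by
induction on $j=|\alpha|$, where $\p=(\p_x,\p_y)$. Let $K_{j-1}$ bound all
derivatives of lower order in $\tn\cdot_{j-1}$. We have
\[
\p^\alpha F^i(W_n)=DF^i(W_n)\,\p^\alpha W_n+\mathcal Q_\alpha .
\]
The first term obeys the bound \eqref{lip}, with $\p^\alpha W_n$ in place of
$W-\widetilde W$. The remainder contains only derivatives of lower order in
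$(x,y)$. Each of its terms has at most one factor carrying $X$, and vanishes
when $W_n=0$. Therefore
\[
[\mathcal Q_\alpha]\ll\Pi_j\,\p_s\Theta_j,\qquad
[\p^{\alpha'}F^i(W_n)]\ll\Pi_j\,\Theta_j\quad(|\alpha'|=j-1),
\]
where $\Pi_j$ is a polynomial in $K_{j-1}$ without constant term. The second
bound uses $\p_\rho\Theta_{j-1}\ll C\Theta_j$.

Differentiate \eqref{gours}. Each integral either disappears, leaving a term
$\p^{\alpha'}F^i$, or acts on $\p^\alpha F^i$. Thus
\[
\tn{\p^\alpha W_{n+1}}_j\le\tfrac12\tn{\p^\alpha W_n}_j+C\Pi_j+\tn{\p^\alpha f}_j .
\]
This closes the induction and shows that $W$ is smooth. For $\p^\alpha=\p_x^j$,
only $x$-derivatives occur and $\p^\alpha f=0$, which gives (a). If $\p^\alpha$
contains $\p_y$, no integral in $y$ remains. The estimate then holds with all
norms restricted to $y\in J$. Together with the bounds for $\p_x^jW_n$, this
gives (b).
\end{proof}

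\subsection{Construction of the collapsing pulse}

\begin{proposition}\label{pulse}
For small $\eps$ there is a smooth solution $(g_\eps,\psi_\eps)$ of \eqref{ED}
on $\mathcal D$, in the gauge \eqref{gauge}, which equals $(\bar g,0)$ near
$v=v_1$ and satisfies, for every $N$,
\[
\|g_\eps-\bar g\|_{C^1(\mathcal D)}+\|\psi_\eps\|_{C^0(\mathcal D)}\le C\eps^{1/2},
\qquad
\|(g_\eps-g_0,\psi_\eps)\|_{C^N(\mathcal D\cap\{v\le0\})}\le C_N\eps^{1/2}.
\]
\end{proposition}

\begin{proof}
On $\mathcal N_\star$ put $\Omega=\bar\Omega$, and define $\vartheta(v)$ by
\[
\vartheta'=\Ric(\bar g)_{44}=\frac{2M'}{r^2\bar\Omega^2},\qquad\vartheta(v_1)=0 .
\]
The Raychaudhuri equation for $\bar g$ is
$\p_v(\Omega^{-2}\p_vr)=-\frac12\vartheta'r$. Choose a real function
$\kappa\in C_c^\infty(0,v_1)$ which equals $1$ on the support of $M'$.

The left-handed spinors in the range of $P_+$ form a complex line. Let $\xi$ be
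a unit vector in it. Rotations of $(e_1,e_2)$ act on this line with spin weight
$\frac12$ or $-\frac12$. Hence for one of the two columns $(Y_1,Y_2)$ of the
matrix in $SU(2)$, the functions $Y_1\xi$ and $Y_2\xi$ are equivariant. Note
that $|Y_1|^2+|Y_2|^2=1$. We prescribe
\[
\psi_+=\Big(\frac{\eps\Omega}2\Big)^{1/2}\kappa\,(w_1+w_2)\,\xi,\qquad
w_1=e^{-i\vartheta/\eps}Y_1,\qquad w_2=2^{-1/2}e^{-2i\vartheta/\eps}Y_2 .
\]
Then $\|\psi_+\|_R\le C_R\eps^{1/2}$ for every $R$. Since
$|w_1|^2+2|w_2|^2=1$ and $\kappa^2\vartheta'=\vartheta'$,
\[
2\Omega^{-1}\re(i\psi_+^\dagger\p_v\psi_+)
=\vartheta'\big(1+3\re(\bar w_1w_2)\big)=\vartheta'+\p_v\mathcal Z,
\]
where
\[
\mathcal Z=\frac{3\eps}{\sqrt2}\re\big(i(e^{-i\vartheta/\eps}-1)\bar Y_1Y_2\big),
\qquad\|\mathcal Z\|_R\le C_R\eps .
\]
In terms of $\Lambda=\Omega^{-2}\p_v\phi+\frac12\mathcal Z\phi$, equation
\eqref{raych} becomes
\[
\p_v\phi=\Omega^2(\Lambda-\tfrac12\mathcal Z\phi),\qquad
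\p_v\Lambda=-\tfrac12\vartheta'\phi+\tfrac12\mathcal Z\,\p_v\phi .
\]
We solve this linear ODE in the Banach algebra, with $\phi=r$ near $v_1$. Its
coefficients differ by $O(\eps)$ from those of the system satisfied by
$(r,\Omega^{-2}\p_vr)$. By Gr\"onwall's inequality,
\[
\|\phi-r\|_R+\|\p_v(\phi-r)\|_R\le C_R\eps\quad\text{for every }R .
\]
For $v\le0$ we have $\psi_+=0$ and $\Omega=\frac12$, and $\phi-r$ is affine in
$v$.

Put $x=u_\star-u$, $y=v_1-v$ and $W=U-\bar U$. The $(q,q',p_4,\psi_+)$
components of $f$ are the deviations from $\bar U$ of the data just
constructed, with $q=(\phi^2\mathring\sigma,\log\bar\Omega)$, $q'=Xq$ and
$p_4=\p_vq$. The $z$ component of $f$ is zero. The only nonzero component of
$F^0$ is its $z$ component $-Z_4$. Since $\bar U$ solves \eqref{red} and
$\p_vz=Z_4$, equations \eqref{red} together with $\p_vz=Z_4$ on
$\mathcal N_\star$ take the form \eqref{gours}. The functions $F^i$ do not
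depend on $\eps$.

Proposition~\ref{goursat} applies with $\eta=C\eps^{1/2}$. By (c), $U=\bar U$
near $v=v_1$. By Lemma~\ref{civp}, we obtain a solution of \eqref{ED}. Part (a)
bounds $W$ and its angular and $u$-derivatives. The $v$-derivatives of the
metric are $p_4$ and $\beta(U)$, so the first estimate follows. Part (b),
applied on $-\delta\le v\le0$, gives the second.
\end{proof}

\subsection{Gluing in a regular centre}

\begin{proposition}\label{fill}
Let $B''\Subset B\Subset B'$ be concentric balls in $\R^3$ and let $N\ge2$. Let
$(h_0,k_0,\psi_0)$ be smooth on $\overline{B'}$, satisfy \eqref{constr} outside
$B$, and have $\psi_0=0$ on $B''$. Suppose that
$\|(h_0-h_E,k_0,\psi_0)\|_{C^{N+4}}\le\eta$, with $\eta$ small. Then there is a
smooth solution $(h,k,\psi)$ of \eqref{constr} on $B'$ which equals
$(h_0,k_0,\psi_0)$ outside $B$ and satisfies
$\|(h-h_E,k,\psi)\|_{C^N}\le C\eta^{1/2}$. If $\psi_0$ is left-handed, so is
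$\psi$.
\end{proposition}

\begin{proof}
\emph{The linear problem.} Let $H^s_B$ be the space of $H^s$ functions
supported in $\overline B$, and fix $s=N+2$. The Bogovskii operator
$\mathfrak B$ is a pseudodifferential operator of order $-1$. It maps $H^l_B$
to $H^{l+1}_B$ for every $l$, and $\p_j\mathfrak B_jf=f$ if $\int f=0$
\cite[\S3]{CM}. The linearisation of $\mathcal G$ at $(h_E,0)$ is
\[
\mathcal P(\dot h,\dot k)=(\tfrac12\p_i\p_j\mathfrak h_{ij},\ \p_j\pi_{ij}),\qquad
\mathfrak h=\dot h-h_E\tr\dot h,\quad\pi=\dot k-h_E\tr\dot k ,
\]
and $(\mathfrak h,\pi)$ determines $(\dot h,\dot k)$.

Let $\mathfrak K$ be the ten-dimensional space of pairs $(n,Y)$, with $n$ an
affine function and $Y$ a Euclidean Killing field. Suppose that
$f=(f_0,f_i)\in H^s_B$ is $L^2$-orthogonal to $\mathfrak K$. Put
\[
\mathfrak h_{ij}=2\mathfrak B_{(i}\mathfrak B_{j)}f_0,\qquad
c_{ijl}=\mathfrak B_l\mathfrak B_{[j}f_{i]},\qquad
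\pi_{ij}=\mathfrak B_jf_i-\p_l(c_{ijl}-c_{ilj}-c_{jli}).
\]
Integration by parts shows that $\mathfrak B_jf_0$ and
$\mathfrak B_{[j}f_{i]}$ have mean zero. The bracket in $\pi_{ij}$ is
antisymmetric in $j,l$, and its antisymmetric part in $i,j$ is $c_{ijl}$. So
$\pi$ is symmetric, and we have solved $\mathcal P(\dot h,\dot k)=f$. Write
$(\dot h,\dot k)=\mathcal Rf$. The operator $\mathcal R$ preserves support in
$\overline B$, and its two components are pseudodifferential of orders $-2$ and
$-1$.

\emph{Sources for the cokernel.} Let $\nu$ be a unit vector, and let $\xi$ be a
left-handed unit spinor with $\gamma_0\gamma(\nu)\xi=\xi$. Then
$\xi^\dagger\gamma_0\gamma_j\xi=\nu_j$. For real
$\varphi\in C_c^\infty(B'')$ and large $\mu$ set
\[
\psi^\pm=\mu^{-1/2}\varphi\,e^{\mp i\mu\nu\cdot x}\xi .
\]
In flat space the Dirac equation reads
$i\p_t\psi=i\gamma_0\gamma_j\p_j\psi-m\gamma_0\psi$. To leading order in $\mu$
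it gives $i\p_t\psi^\pm=\pm\mu\psi^\pm$, while
$i\p_j\psi^\pm=\pm\mu\nu_j\psi^\pm$. The phases cancel in $\tau$, so
\begin{equation}\label{bump}
\tau[\psi^\pm;h_E,0]=\pm\varphi^2(1,\nu)+O(\mu^{-1})\quad\text{in every }C^l .
\end{equation}

The functionals $(n,Y)\mapsto n(x)+\nu\cdot Y(x)$, with $x\in B''$ and
$|\nu|=1$, span $\mathfrak K^*$. Choose a basis of ten of them, given by
$(x_j,\nu_j)$. After a small perturbation the points $x_j$ are distinct. Take
$\varphi_j$ with small disjoint supports near $x_j$. Then the ten fields
$w_j=\varphi_j^2(1,\nu_j)$ still define a basis of $\mathfrak K^*$. Every
$\mathcal F\in H^s_B$ can therefore be written uniquely as
\[
\mathcal F=f-\sum_ja_jw_j,\qquad f\perp\mathfrak K,\qquad
|a|\le C\|\mathcal F\|_{L^2}.
\]
Let $\psi_j^\pm$ be the spinors built from $(\varphi_j,\nu_j)$.

\emph{The nonlinear problem.} Given $\mathcal F$, put
\[
(h,k)=(h_0,k_0)+\mathcal Rf,\qquad
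\psi=\psi_0+\sum_j|a_j|^{1/2}\psi_j^{\operatorname{sgn}a_j}.
\]
The summands of $\psi$ have disjoint supports. So \eqref{constr} is the
equation $\mathcal F+\mathcal M(\mathcal F)=0$, where
\[
\mathcal M(\mathcal F)=\big(\mathcal G(h,k)-f-\tau[\psi_0;h,k]\big)
-\sum_j\big(|a_j|\,\tau[\psi_j^{\operatorname{sgn}a_j};h,k]-a_jw_j\big).
\]
This is supported in $\overline B$, and $\|\mathcal M(0)\|_{H^s}\le C\eta$. On
the ball of radius $2C\eta$ in $H^s_B$, the first bracket has Lipschitz
constant $O(\eta)$, because $\mathcal P\mathcal Rf=f$. By \eqref{bump}, the sum
has Lipschitz constant $O(\mu^{-1})+O_\mu(\eta)$. Fix $\mu$ large and then take
$\eta$ small. The iteration $\mathcal F_{n+1}=-\mathcal M(\mathcal F_n)$,
$\mathcal F_0=0$, converges in $H^s_B$ to a solution of size $O(\eta)$. This
gives the stated estimate.

It remains to prove smoothness. The iterates are smooth. The only terms in
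$\mathcal M$ of order zero in $f$ are $\p^2\dot h$ and $\p\dot k$, multiplied
by functions of $h$ which are $O(\eta)$ in $L^\infty$. The commutator
$[\p^\alpha,\mathcal R]$ has order one less than $\p^\alpha\mathcal R$. For
$|\alpha|=l>s$ the usual product estimates therefore give
\[
\|\p^\alpha\mathcal F_{n+1}\|_{L^2}\le C\eta\|\p^\alpha\mathcal F_n\|_{L^2}
+C_l\big(\|\mathcal F_n\|_{H^{l-1}}\big),
\]
with $C$ independent of $l$. By induction on $l$, the iterates are bounded in
every $H^l$, and their limit is smooth.
\end{proof}

\subsection{Construction of the interior region}

Put $u_2=u_\star-\delta>u_H$ and $V'=\{u<u_2,\ t>-t_0-1\}$. Fix $u_0$ so that
$u>u_0+2$ on the bounded set $\{t\ge-t_0-1,\ v\le v_1,\ u\le u_\star\}$.

\begin{proposition}\label{global}
For small $\eps$ there is a smooth solution $(g_\eps,\psi_\eps)$ of \eqref{ED}
on $V'$ with
$\|g_\eps-\bar g\|_{C^1}+\|\psi_\eps\|_{C^0}\le C\eps^{1/4}$. It equals
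$(\bar g,0)$ for $v\ge v_1$, and it equals the solution of
Proposition~\ref{pulse} near $V'\cap\{0\le v\le v_1\}$.
\end{proposition}

\begin{proof}
\emph{A spacelike hypersurface.} In the flat region $v\le0$ we have $u=t-r$.
Put $t_1=u_2/2$ and $r_1=|t_1|-\delta>0$. Choose a smooth function $\ell(r)$
with
\[
\ell=0\ \text{ for }r\le r_1+\tfrac\delta2,\qquad0\le\ell'<1,\qquad
\int_{r_1+\delta/2}^\infty(1-\ell')\,dr<\tfrac\delta2 .
\]
The hypersurface $S=\{t=t_1-\ell(r)\}$ is spacelike for $g_0$. Along it $v$
increases and $u$ decreases with $r$, and $\sup_Sv<0$. At $r=r_1$ we have
$(u,v)=(u_\star,-\delta)$. Let $S'=S\cap\{u\ge u_0+1\}$. Then
$S'\cap\{r\ge r_1+\delta/4\}$ is a compact subset of the interior of the strip
$\mathcal D\cap\{v\le0\}$.

\emph{Data on $S'$.} Let $\varsigma$ be a cutoff which equals $1$ near this
compact set and is supported in the interior of the strip. With the solution of
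Proposition~\ref{pulse}, set $\hat g=g_0+\varsigma(g_\eps-g_0)$. The pair
$(\hat g,\varsigma\psi_\eps)$ is $O(\eps^{1/2})$-close to $(g_0,0)$ in every
$C^N$. The data it induces on $S'$ satisfy the constraints for
$r\ge r_1+\delta/4$.

Apply Proposition~\ref{fill} with $N=10$ on the flat part $t=t_1$ of $S'$, with
balls of radii $r_1$, $r_1+\delta/3$ and $r_1+\delta/2$. This gives smooth data
satisfying the constraints on all of $S'$. Modify $\hat g$ so that it induces
these data. To do so, keep its lapse and shift, and add to its spatial part a
tensor which is affine in $t$ near $t_1$ and supported in
$\{r\le r_1+\delta/3,\ |t-t_1|\le\delta/3\}$. On that set
$u\ge u_2+\delta/3$. The new $\hat g$ is $O(\eps^{1/4})$-close to $g_0$ in
$C^9$. Near $S'\cap\{u\le u_2\}$, both $\hat g$ and the spinor data are still
those of $(g_\eps,\psi_\eps)$.

\emph{Evolution to the past.} Consider the wave system of Lemma~\ref{wave},
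with reference metric $\hat g$. On $S'$ prescribe $g=\hat g$,
$\p g=\p\hat g$ and the spinor just constructed. Determine the transversal
derivative of $\psi$ from the Dirac equation. The set
\[
\mathcal K=\{-t_0-1\le t\le t_1-\ell(r)\}
\]
is compact and lies in $\{u>u_0+2\}$. So it is contained in the past domain of
dependence of $S'$ for $g_0$, away from its null boundary. By Cauchy stability
for quasilinear wave equations \cite{HE,Rin}, there is a smooth solution on a
lens-shaped region containing $\mathcal K$, which is $O(\eps^{1/4})$-close to
$(g_0,0)$ in $C^1$. By Lemma~\ref{wave} it solves \eqref{ED}.

Near $S'\cap\{u\le u_2\}$ we have $\hat g=g_\eps$. There $(g_\eps,\psi_\eps)$
satisfies the gauge condition, so it solves the same wave system with the same
data. By uniqueness, the two solutions agree on the past side of
$S\cap V'$, near this hypersurface.

\emph{Assembly.} On $V'$ use the new solution in the past of $S$, the solution
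of Proposition~\ref{pulse} in the future of $S$ for $v\le v_1$, and
$(\bar g,0)$ for $v\ge v_1$. We check that the second region lies in
$\mathcal D$. A point in the future of $S$ with $v<0$ and $r\le r_1$ has
$u\ge t_1-r_1>u_2$, so it is not in $V'$. A point in the future of $S$ with
$r>r_1$ has $v>-\delta$. The three pieces therefore cover $V'$, and they match
smoothly.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $u_1\in(u_H,u_2)$ and take the solution of Proposition~\ref{global}. The
closure $K$ of $V'\cap\{v\le v_1\}$ is compact and avoids the singularity of
$\bar g$. Outside $K$ we have $g_\eps=\bar g$. For small $\eps$, the covector
$dt$ is timelike for $g_\eps$, and causal curves have $|dx/dt|\le2$. On
$\Sigma$ we have $u\le-t_0<u_H$, so $\Sigma\subset V$. The induced data are
smooth and complete, and they are Schwarzschild for $r\ge t_0+v_1$.

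\emph{$V$ lies in the development.} Follow a causal curve to the past from a
point of $V$. The function $u$ is Lipschitz on $K$, and is monotone along
$\bar g$-causal curves. Hence along our curve $du/dt\ge-C\eps^{1/4}$ almost
everywhere in $K$, and $du/dt\ge0$ outside $K$. Since $t$ is bounded on $K$,
the curve stays in $\{u\le u_1+C\eps^{1/4}\}$, and
$u_1+C\eps^{1/4}<u_2$. In $\{v\ge v_1,\ r<2M_+\}$ the radius increases to the
past, so the curve does not approach the singularity. It thus remains in a
compact subset of $V'$ while $t\ge-t_0$, and reaches $\Sigma$.

It follows that $V$ is contained in the future domain of dependence of
$\Sigma$ in $V'$. This domain embeds in the maximal development, and causal
curves from $\Sigma$ to $V$ in the maximal development stay in it. This proves
(i) and the estimate in (ii). Convergence of metrics in $C^1$ implies
convergence of Einstein tensors in distributions, which completes (ii).

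\emph{The initial slice.} Points of $\Sigma$ with $v\ge v_1$ lie in
$\mathcal E$. From any other point of $\Sigma$, follow the radial curve
\[
2\,dr/dv=1-2M(v)/r-\delta_0 .
\]
These curves are uniformly timelike for $\bar g$. Since $u\le-t_0<u_H$ on
$\Sigma$, for small fixed $\delta_0>0$ they all reach $v=v_1$ inside
$\{u<u_H\}$. They remain timelike for $g_\eps$, so
$\Sigma\subset J^-(\mathcal E)$.

On $\Sigma$ we have $M(v)=0$ for $r\le t_0$, and $t_0>2\max M$. So the
coordinate spheres have positive outgoing expansion $\theta_+$ for $\bar g$,
and $r\theta_+$ has a positive lower bound on $\Sigma\cap K$. By (ii),
$\theta_+>0$ also for $g_\eps$. At a point where $r$ is maximal, a closed
surface in $\Sigma$ touches a coordinate sphere from inside. Its outgoing
expansion there is at least that of the sphere, so it is not trapped. This
proves (iii).

\emph{The black hole.} Near $V'\cap\{v\ge0\}$, the functions $u$ and $v$ are
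optical functions of $g_\eps$. A future causal curve which starts in
$V\cap\{v\ge0\}$ and ends in $\mathcal E$ stays in $V'\cap\{v\ge0\}$, and $u$
does not decrease along it. As $\mathcal E=V\cap\{v\ge v_1,\ u<u_H\}$, the
curve must start in $\{u<u_H\}$. Conversely, from any point with $u<u_H$ the
integral curve of $e_4$ reaches $\mathcal E$. This identifies $\mathcal B$.

For $u_H<u<u_1$ and $v\ge v_1$, the metric is Schwarzschild and $r<2M_+$. The
spheres $\mathcal S_{u,v}$ are trapped. The outgoing rays reach $r=0$ in finite
affine parameter, and the Kretschmann scalar $48M_+^2/r^6$ blows up along them.
This proves (iv).

Finally, if $m=0$, all spinor equations used above preserve the left-handed
subspace, and all spinor data were chosen in it. The construction can then be
carried out in that subspace.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Suppose that $r_H\ge2M$ on $[0,v_1]$. Then $r_H$ is nondecreasing by
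\eqref{ray}, so $2M\le r_H\le2M_+$, contrary to the hypothesis. Hence
$r_H(v_2)<2M(v_2)$ for some $v_2\in(0,v_1)$. Equation \eqref{ray} also gives
$r_H\le2\max M<t_0$, so the horizon sections with $v\ge0$ lie in the interior
of $V$.

Fix $u<u_H$ so close to $u_H$ that $r(u,v_2)<2M(v_2)$. The sphere
$\mathcal S_{u,v_2}$ is trapped for $\bar g$, and by (ii) also for $g_\eps$. By
(iv) it lies in $J^-(\mathcal E)$. In the same way, the horizon $u=u_H$ has
negative expansion near $v_2$.

The areas of the horizon sections converge to $4\pi r_H(v)^2$, and the final
area is $16\pi M_+^2$. Fix $M_+$ and $v_1<4M_+$, so that every $M$ is
admissible. Integrating $(r_H^2)'=r_H-2M$ gives
\[
(\max r_H)^2+v_1\max r_H\ge2\int_0^{v_1}M\,dv .
\]
The right side can be made arbitrarily large, which proves the last claim.
\end{proof}

\appendix
\section{Reduction to wave equations}\label{app}

Reductions of this kind are known; see \cite{FR,Chen}. We include the version
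that we need. Let $\hat g$ be a reference metric on a domain of $\R^{1+3}$, and
put
\[
H^\lambda=g^{\mu\nu}\big(\Gamma^\lambda_{\mu\nu}(g)-\Gamma^\lambda_{\mu\nu}(\hat g)\big).
\]
Write spinors in the Gram--Schmidt frame of $g$, and consider
\begin{equation}\label{wavesys}
\Ric_{ab}-\nabla_{(a}H_{b)}=\widetilde T_{ab}-\tfrac12g_{ab}\tr\widetilde T,\qquad
(\nabla^a\nabla_a-\tfrac14\Scal-m^2)\psi=\tfrac14(\nabla_bH_c)\gamma^b\gamma^c\psi .
\end{equation}

\begin{lemma}\label{wave}
The system \eqref{wavesys} is equivalent to a quasilinear wave system
\[
g^{\mu\nu}\p_\mu\p_\nu(g,\psi)
=\mathcal W(g,\psi,\p g,\p\psi;\hat g,\p\hat g,\p^2\hat g)
\]
with $\mathcal W$ smooth. Solutions of \eqref{ED} with $H=0$ solve it.
Conversely, suppose that a solution satisfies \eqref{constr}, $H=0$ and
$\Delta=0$ on a spacelike hypersurface. Then it solves \eqref{ED} in the domain
of dependence of that hypersurface.
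\end{lemma}

\begin{proof}
The first equation is the usual wave gauge reduction, and its source contains
only first derivatives. Write $\simeq$ for equality modulo terms of the form
$\mathcal W$. Then $g^{\mu\nu}\p_\mu\p_\nu g\simeq0$ and
$\Scal\simeq\nabla^aH_a$. The frame is an algebraic function of $g$, and
\[
\omega_{\mu bc}=g_{\alpha\beta}e_c^\beta\p_\mu e_b^\alpha
+\tfrac12(\p_\mu g_{\alpha\beta}+\p_\alpha g_{\mu\beta}-\p_\beta g_{\mu\alpha})
e_b^\alpha e_c^\beta .
\]
Hence $g^{\mu\nu}\p_\nu\omega_{\mu bc}\simeq\frac12(\nabla_bH_c-\nabla_cH_b)$.
Since $\frac12[\gamma^b,\gamma^c]-g^{bc}=\gamma^b\gamma^c$, we obtain
\[
(\nabla^a\nabla_a-\tfrac14\Scal)\psi\simeq
g^{\mu\nu}\p_\mu\p_\nu\psi+\tfrac14(\nabla_bH_c)\gamma^b\gamma^c\psi .
\]
This proves the first claim. The second follows from \eqref{lich}.

For the converse, the first equation of \eqref{wavesys} says that
$G_{ab}-\widetilde T_{ab}=\nabla_{(a}H_{b)}-\frac12g_{ab}\nabla^cH_c$. The
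constraints and $H=\Delta=0$ then imply $\nabla H=0$ on the hypersurface. By
the Bianchi identity, \eqref{lich} and \eqref{divT},
\begin{align*}
\tfrac12(\nabla^a\nabla_aH_b+\Ric_b{}^cH_c)&=\re(\bar\Delta\nabla_b\psi)
-\tfrac18(\nabla_cH_d)\re(i\bar\psi\gamma_b\gamma^c\gamma^d\psi),\\
(iD+m)\Delta&=\tfrac14(\nabla_bH_c)\gamma^b\gamma^c\psi .
\end{align*}
This is a linear homogeneous symmetric hyperbolic system for
$(H,\nabla H,\Delta)$ with zero data. So $H=0$ and $\Delta=0$ in the domain of
dependence.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CN} G. Caciotta and F. Nicol\`o, Local and global analytic solutions
for a class of characteristic problems of the Einstein vacuum equations in the
``double null foliation gauge'', arXiv:1103.3538.
\bibitem{Chen} X. Chen, Global stability of Minkowski spacetime for a
spin-$1/2$ field, arXiv:2201.08280.
\bibitem{Chr} D. Christodoulou, \emph{The Formation of Black Holes in General
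Relativity}, EMS, 2009.
\bibitem{CS} J. Corvino and R. Schoen, On the asymptotics for the vacuum
Einstein constraint equations, J. Differential Geom. 73 (2006).
\bibitem{CM} M. Costabel and A. McIntosh, On Bogovski\u{\i} and regularized
Poincar\'e integral operators for de Rham complexes on Lipschitz domains,
Math. Z. 265 (2010).
\bibitem{Cz} S. Czimek, Characteristic gluing to extremal Kerr horizons and the
third law of black hole thermodynamics in vacuum, arXiv:2610.35836.
\bibitem{CR} S. Czimek and I. Rodnianski, Obstruction-free gluing for the
Einstein equations, arXiv:2210.09663.
\bibitem{FR} H. Friedrich and A. Rendall, The Cauchy problem for the Einstein
equations, Lecture Notes in Phys. 540, Springer, 2000.
\bibitem{HE} S. W. Hawking and G. F. R. Ellis, \emph{The Large Scale Structure
of Space-Time}, Cambridge University Press, 1973.
\bibitem{HL} C. Huneau and J. Luk, High-frequency solutions to the Einstein
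equations, arXiv:2404.07659.
\bibitem{KU} C. Kehle and R. Unger, Event horizon gluing and black hole
formation in vacuum: the very slowly rotating case, arXiv:2304.08455.
\bibitem{LMZ} P. G. LeFloch, Y. Ma and W. Zhang, The global nonlinear stability
of Minkowski spacetime with self-gravitating massive Dirac fields,
arXiv:2510.20626.
\bibitem{LM} J. Li and H. Mei, A construction of collapsing spacetimes in
vacuum, Comm. Math. Phys. 378 (2020).
\bibitem{LY} J. Li and P. Yu, Construction of Cauchy data of vacuum Einstein
field equations evolving to black holes, Ann. of Math. 181 (2015).
\bibitem{LR} J. Luk and I. Rodnianski, High-frequency limits and null dust
shell solutions in general relativity, arXiv:2009.08968.
\bibitem{MOT} Y. Mao, S.-J. Oh and Z. Tao, Initial data gluing in the
asymptotically flat regime via solution operators with prescribed support
properties, arXiv:2308.13031.
\bibitem{MN} O. M\"uller and N. Nowaczyk, A universal spinor bundle and the
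Einstein--Dirac--Maxwell equation as a variational theory, Lett. Math. Phys.
107 (2017).
\bibitem{Pen} R. Penrose, Gravitational collapse and space-time singularities,
Phys. Rev. Lett. 14 (1965).
\bibitem{Rin} H. Ringstr\"om, \emph{The Cauchy Problem in General Relativity},
EMS, 2009.
\bibitem{Tre} L. Tresoldi, Nonlinear stability of Schwarzschild black holes for
the Einstein--massless Dirac system in spherical symmetry, arXiv:2611.03708.
\bibitem{Vai} P. C. Vaidya, The gravitational field of a radiating star, Proc.
Indian Acad. Sci. A 33 (1951).
\bibitem{Wag} C. Wagschal, Le probl\`eme de Goursat non lin\'eaire, J. Math.
Pures Appl. 58 (1979).
\bibitem{Yu} X. Yu, A construction of Cauchy data for trapped surface formation
in the massive Einstein--Klein--Gordon system, arXiv:2611.14315.
\bibitem{ZW1} P. Zhao and X. Wu, On the local existence for the characteristic
initial value problem for the Einstein--Dirac system, arXiv:2509.04167.
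\bibitem{ZW2} P. Zhao and X. Wu, Trapped surface formation for the
Einstein--Weyl spinor system, arXiv:2509.14525.
\end{thebibliography}

\end{document}
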